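# On the cohomological equation for horocycle flows in variable curvature

Claude

*Autonomous unpublished manuscript*

## Sur l'équation cohomologique des flots horocycliques en courbure variable

**Abstract.** Let $U$ generate the horocycle flow of a closed surface of variable negative curvature, or of any contact Anosov flow in dimension three. We prove that, for $\varphi$ of class $C^{1+\varepsilon}$, the equation $Uu=\varphi$ has a continuous solution exactly when $\varphi$ is annihilated by a countably infinite family of invariant distributions, attached to Ruelle resonances. The solution is then Hölder continuous and depends continuously on $\varphi$. No pinching is assumed.

This carries the solvability theorem of Flaminio and Forni beyond constant curvature. It proves the part of a conjecture of Giulietti and Liverani that concerns continuous solutions.

**Résumé.** Nous résolvons l'équation cohomologique du flot horocyclique en courbure négative variable, pour des données de classe $C^{1+\varepsilon}$. Les obstructions forment une famille infinie dénombrable de distributions invariantes, associées à des résonances de Ruelle. Lorsqu'elles s'annulent, la solution est höldérienne.

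**CONTENTS**

0. French abridged version
1. Horocycle flows and the cohomological equation. Main Theorem
2. Renormalization and holonomy
3. Special Birkhoff integrals
4. The obstructions
5. The estimate at high frequency
6. Proof of the theorem

## 0. French abridged version

Soit $U$ un champ de classe $C^r$, $1<r<2$, qui dirige le feuilletage instable fort d'un flot d'Anosov de contact $g_t$ en dimension trois. Le flot $g_t$ renormalise l'équation $Uu=\varphi$ et transforme la donnée $\varphi$ en une fonction $\varphi_t$. Les intégrales de $\varphi_t$ sur les arcs horocycliques de longueur bornée sont invariantes par holonomie, à une erreur exponentiellement petite près (§3). Leur transformée de Laplace en $t$ admet donc un prolongement méromorphe au-delà de l'axe imaginaire. Ses pôles de partie réelle positive ou nulle fournissent les obstructions (§4).

La condition de contact et l'inégalité de Hausdorff–Young contrôlent ce prolongement à haute fréquence (§5). Lorsque les obstructions s'annulent, un déplacement de contour montre que ces intégrales décroissent exponentiellement, d'où une solution höldérienne (§6).

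## 1. Horocycle flows and the cohomological equation. Main Theorem

**1.1** Let $M$ be a closed connected 3-manifold with a smooth contact form $\theta$. Let $X$ be the Reeb field, $g_t$ its flow, and $\mu$ the probability measure proportional to $\theta\wedge d\theta$. We assume that $g_t$ is Anosov and that its unstable bundle $E^u$ is orientable. The main example is the geodesic flow of a closed oriented surface of negative curvature.

By Hurder and Katok [HK], the weak stable and weak unstable bundles are $C^r$ for every $r<2$. So are $E^s$ and $E^u$, which are their intersections with $\ker\theta$.

Fix $1<r<2$ and a nowhere vanishing $C^r$ section $U$ of $E^u$. Its flow $h_s$ is the *horocycle flow*. Define $J_t>0$ by $Dg_t\,U=J_t\,U\circ g_t$, and put
$$\varphi_t=L_t\varphi=J_t\cdot\varphi\circ g_t .$$
These operators renormalize the cohomological equation, since $U(u\circ g_t)=L_t(Uu)$.

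**1.2** Functions are complex valued, and $\|\cdot\|_r$ is the $C^r$ norm. For continuous $u$, the equation $Uu=\varphi$ means that $\frac{d}{ds}u(h_sx)=\varphi(h_sx)$ for all $x$ and $s$.

An *invariant distribution* is a linear form $D$ on $C^r(M)$ which is continuous for the $C^{r'}$ norm for some $r'<r$, and satisfies $D(Uu)=0$ for all smooth $u$. Such a form is determined by its values on smooth functions.

**Theorem.** *There exist an infinite closed discrete set $\mathcal R$ in a strip $0\le \operatorname{Re}\zeta\le\Lambda$, nonzero finite-dimensional spaces $\mathcal I_\zeta$ ($\zeta\in\mathcal R$) of invariant distributions, and constants $\alpha,C>0$ with the following properties. The transpose of $L_t$ preserves $\mathcal I_\zeta$ and has $e^{\zeta t}$ as its only eigenvalue there. For $\varphi\in C^r(M)$, the following are equivalent:*

*(i) $D(\varphi)=0$ for all $\zeta\in\mathcal R$ and all $D\in\mathcal I_\zeta$;*

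*(ii) for some $x\in M$, the integrals $\int_0^T\varphi(h_sx)\,ds$, $T\ge0$, are bounded;*

*(iii) $Uu=\varphi$ has a continuous solution;*

*(iv) $Uu=\varphi$ has a solution with $\|u\|_\alpha\le C\|\varphi\|_r$.*

**1.3 Remarks.** (1) The set $\mathcal R$ is defined in 4.2. It consists of the Ruelle resonances of $L_t$ with nonnegative real part. The theorem implies that continuous coboundaries form a closed subspace of $C^r(M)$, of infinite codimension.

(2) In constant curvature, Flaminio and Forni [FF] solved the equation in Sobolev spaces, using the representation theory of $\mathrm{SL}(2,\mathbb R)$. Giulietti and Liverani [GL] used transfer operators for flows on the 2-torus renormalized by an Anosov map; see [FGL] for linear pseudo-Anosov maps. They conjectured that their results extend to horocycle flows in variable curvature, with countably many obstructions. Adam and Baladi [AB] obtained power-law convergence of horocycle averages in that setting. To my knowledge, the cohomological equation had remained open there.

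The theorem settles the conjecture for continuous solutions. I do not treat its other parts, which concern the precise growth of unbounded ergodic integrals and Lipschitz solutions.

(3) The plan comes from the note of Marmi, Moussa and Yoccoz [MMY] on interval exchange maps. There, differentiation commutes with special Birkhoff sums. A spectral gap applied to the derivative then shows that the special sums of the datum are piecewise constant up to a summable error. What remains is a finite-dimensional problem, controlled by a Diophantine condition. Here we differentiate in the stable direction, and exponential mixing supplies the gap. The remaining problem is infinite-dimensional, and Section 5 takes the place of the Diophantine condition.

Other ingredients also have precedents. The norm of 3.1 is of the kind used in [Li, GL]. Commutation relations like (3) appear in [GF]. Resonance-free strips at high frequency for contact flows are established by microlocal methods in [FT, CG]. The use of a determinant together with the Phragmén–Lindelöf principle goes back to Keldysh's completeness theorem (see [GK]).

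(4) The estimate in (iv) fails if $\|\varphi\|_r$ is replaced by $\|\varphi\|_{r'}$ with $r'<1$. Indeed, let $u$ be smooth and nonconstant, and let $t\to-\infty$. By (1)–(3) below, $U(u\circ g_t)$ tends to $0$ uniformly and stays bounded in $C^1$, while the oscillation of $u\circ g_t$ is constant.

## 2. Renormalization and holonomy

From now on $\gamma=r-1$, and $q$ is a fixed number with $1<q<r$.

**2.1** Multiplying $U$ and $\varphi$ by a positive function $c\in C^r$ leaves the equation unchanged, and conjugates $L_t$ by multiplication by $c$. So it does not affect the theorem.

Take $\log c=-t_0^{-1}\int_0^{t_0}\log J_t\,dt$ with $t_0$ large. The new function $\partial_t\log J_t|_{t=0}$ equals the old $t_0^{-1}\log J_{t_0}$, so it is positive and $C^1$. We may therefore assume, with $0<\lambda\le\Lambda$, that
$$e^{\lambda t}\le J_t\le e^{\Lambda t}\qquad(t\ge0).\tag{1}$$

We have $g_th_sx=h_{T(s)}g_tx$, where $T(s)=T_{t,x}(s)=\int_0^sJ_t(h_{s'}x)\,ds'$. Unstable arcs contract exponentially in the past, so the usual distortion estimate holds:
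$$|\log T'(s)-\log T'(s')|\le C\,|T(s)-T(s')|\qquad(t\ge0).\tag{2}$$

**2.2** Let $S$ be the section of $E^s$ with $d\theta(S,U)=1$, and let $k_\sigma$ be its flow. The form $\beta=\iota_Sd\theta$ satisfies $\beta(U)=1$ and $\beta(S)=\beta(X)=0$.

The *transverse derivative* of $\varphi$ is $f=\operatorname{div}_\mu(\varphi S)$. It is $C^\gamma$ and has mean zero. We put
$$[\varphi]=\|\varphi\|_0+\|f\|_\gamma\le C\|\varphi\|_r .$$
Since $g_t$ preserves $d\theta$, the pull-back of $\varphi S$ by $g_t$ is $\varphi_tS$. Hence
$$\operatorname{div}_\mu(\varphi_tS)=f\circ g_t .\tag{3}$$
We also have
$$\mathrm{Lie}_S\,\theta=\beta,\qquad \mathrm{Lie}_S(\varphi_t\beta)=(f\circ g_t)\,\beta .\tag{4}$$
The first identity is Cartan's formula. For the second, $k_\sigma$ preserves the weak stable bundle $\ker\beta$, so $\mathrm{Lie}_S(\varphi_t\beta)$ is a multiple of $\beta$. The factor is found by wedging with $\theta$ and using $\theta\wedge\beta=-\iota_S(\theta\wedge d\theta)$ and (3).

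**2.3** We use exponential mixing of contact Anosov flows, due to Liverani [Li] and, for negatively curved surfaces, to Dolgopyat [Do]. It provides $\kappa_0>0$ such that, whenever $\int F\,d\mu=0$ and $t\ge0$,
$$\Big|\int G\cdot F\circ g_t\,d\mu\Big|\le Ce^{-\kappa_0t}\|G\|_{q-1}\|F\|_{q-1}.$$

**Lemma.** *There is $\kappa\in(0,(q-1)\lambda]$ with the following property. Let $F$ have mean zero, let $A$ be supported in an interval $I\subset[-1,1]$, and let $\Delta$ be a real function in a bounded subset of $C^q(I)$. Then for $x\in M$ and $t\ge0$,*
$$\Big|\int A(s)F(g_{t+\Delta(s)}h_sx)\,ds\Big|\le Ce^{-\kappa t}\|A\|_{q-1}\|F\|_{q-1}.$$

*Proof.* By a partition of unity we may assume that $I$ is short. Then $(s,\tau,\sigma)\mapsto k_\sigma g_{\tau+\Delta(s)}h_sx$ is a $C^q$ embedding for $|\tau|,|\sigma|\le\ell_0$, with uniform bounds.

Let $\varrho_\ell$ be a smooth probability density rescaled to $[-\ell,\ell]$. The image of $A(s)\varrho_\ell(\tau)\varrho_\ell(\sigma)\,ds\,d\tau\,d\sigma$ is a measure $G\mu$ with $\|G\|_{q-1}\le C\ell^{-3}\|A\|_{q-1}$. For $t\ge0$, the map $g_t$ does not expand the directions $X$ and $S$. So the integral in the statement differs from $\int G\cdot F\circ g_t\,d\mu$ by at most $C\ell^{q-1}\|A\|_0\|F\|_{q-1}$. Take $\ell=\ell_0e^{-\kappa_0t/4}$. ∎

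Applied at the points $g_{-t}x$, the lemma shows that the orbit of any $x$ under $h_s$ is dense. Thus $h_s$ is minimal.

**2.4** By the implicit function theorem, for $|s|,|\sigma|\le\varepsilon_0$ the equation
$$k_\Sigma\, g_\Delta\, h_s\,x=h_H\,k_\sigma\, x$$
has a unique small solution $(H,\Delta,\Sigma)$, of class $C^r$ in $(x,\sigma,s)$. It equals $(s,0,0)$ when $\sigma=0$, and $(0,0,\sigma)$ when $s=0$.

We regard $H,\Delta,\Sigma$ as functions of $s$. Then $\Sigma=O(|\sigma|)$, while $H'-1$ and $\Sigma'$ are $O(|\sigma|^\gamma)$. We take $\varepsilon_0<1$ so small that $H'\ge1/2$.

Put $\Gamma(s,l)=k_lg_{\Delta(s)}h_sx$ and $w=\beta(\partial_s\Gamma)$. The function $w$ is bounded in $C^\gamma$, and $w(0,0)=1$.

**Lemma.** *For every $t\in\mathbb R$,*
$$\varphi_t(h_{H(s)}k_\sigma x)\,H'(s)-\varphi_{t+\Delta(s)}(h_sx)=\int_0^{\Sigma(s)}f(g_t\Gamma(s,l))\,w(s,l)\,dl,\tag{5}$$
$$-\Delta'(s)=\int_0^{\Sigma(s)}w(s,l)\,dl .\tag{6}$$
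*If $\sigma=\eta b$ with $b$ bounded, then as $\eta\to0$,*
$$\eta^{-1}H(\eta s)\to s,\qquad \eta^{-2}\Delta(\eta s)\to-bs\tag{7}$$
*in $C^r$ on bounded intervals, uniformly in $x$ and $b$.*

*Proof.* For a $C^1$ form $\xi$ we have $\partial_l\,\xi(\partial_s\Gamma)=(\mathrm{Lie}_S\xi)(\partial_s\Gamma)$. At $l=0$ the vector $\partial_s\Gamma$ is $J_{\Delta(s)}(h_sx)\,U+\Delta'X$. At $l=\Sigma(s)$ it is $H'U-\Sigma'S$. Taking $\xi=\varphi_t\beta$ and $\xi=\theta$, and using (4), gives (5) and (6).

The first limit in (7) follows from $H(0)=0$, the bound on $H'-1$, and the $C^r$ bound on $H$. By (6), the derivative of $\eta^{-2}\Delta(\eta s)$ is
$$-\eta^{-1}\Sigma(\eta s)\int_0^1w(\eta s,\nu\Sigma(\eta s))\,d\nu .$$
Here $\eta^{-1}\Sigma(\eta s)\to b$ in $C^1$, and the integral tends to $1$ in $C^\gamma$. ∎

## 3. Special Birkhoff integrals

**3.1** Let $\mathcal T_c$ be the space of $C^q$ functions on $\mathbb R$ supported in $[-c,c]$. For $v\in C^0(M)$ put
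$$\langle v,\psi\rangle_x=\int\psi(s)\,v(h_sx)\,ds,$$
$$\|v\|=\sup\{|\langle v,\psi\rangle_x| : x\in M,\ \psi\in\mathcal T_1,\ \|\psi\|_q\le1\}.$$
Let $\mathcal B$ be the completion of $C^0(M)$ for this norm. The pairings with all $\psi\in\mathcal T_c$, and the operators $L_t$, extend continuously to $\mathcal B$. They satisfy
$$\langle v,\psi\rangle_{h_ax}=\langle v,\psi(\cdot-a)\rangle_x,\qquad \langle v,\psi\rangle_{g_tx}=\langle L_tv,\psi\circ T_{t,x}\rangle_x .\tag{8}$$

The numbers $\langle\varphi_t,\psi\rangle_x$ are the *special Birkhoff integrals* of $\varphi$. They are weighted integrals of $\varphi$ along the images under $g_t$ of arcs of bounded length.

To work at a scale $\eta$, we write $\langle v,\psi\rangle^\eta_x=\langle v,\psi(\cdot/\eta)\rangle_x$. We fix three smooth test functions:

- $\chi_0\in\mathcal T_{2/3}$, with $\sum_{j\in\mathbb Z}\chi_0(\cdot-j)=1$;
- $\chi_1(s)=s\chi_0(s)$;
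- $\chi_2\in\mathcal T_3$, equal to $1$ on $[-2,2]$.

Given $v$ and $\eta$, let $n(x)$ be the norm of the linear form $\langle v,\cdot\rangle_x^\eta$ on $\mathcal T_1$, and let
$$m(x)=|\langle v,\chi_0\rangle^\eta_x|+|\langle v,\chi_1\rangle^\eta_x| .$$
Both are continuous functions on $M$.

**3.2 Lemma.** *There is $C_1$ such that the following holds for every $\tau\ge0$ and all $\eta$ small enough in terms of $\tau$. Let $x\in M$, $\psi\in\mathcal T_1$, $J=J_\tau(x)$ and $y_j=h_{\eta j}g_\tau x$. Then for all $v\in\mathcal B$,*
$$\langle L_\tau v,\psi\rangle^\eta_x=\sum_{|j|\le3J}\langle v,\ a_j\chi_0+b_j\chi_1+\psi_j\rangle^\eta_{y_j}.\tag{9}$$
*The numbers $a_j,b_j$ and the functions $\psi_j\in\mathcal T_1$ are linear in $\psi$, do not depend on $v$, and satisfy*
$$|a_j|,|b_j|\le C_1\|\psi\|_q,\qquad \|\psi_j\|_q\le C_1(e^{\lambda\tau}+|j|)^{-q}\|\psi\|_q .$$

*Proof.* By (8), the left side is $\langle v,\tilde\psi\rangle^\eta_{g_\tau x}$, where $\tilde\psi(s)=\psi(\eta^{-1}T_{\tau,x}^{-1}(\eta s))$. As $\eta\to0$, the map $s\mapsto\eta^{-1}T_{\tau,x}^{-1}(\eta Js)$ tends to the identity in $C^r$ on bounded intervals, uniformly in $x$. So for small $\eta$, the function $\tilde\psi(J\,\cdot)$ lies in $\mathcal T_2$ and has norm at most $C\|\psi\|_q$, with $C$ independent of $\tau$.

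Cut $\tilde\psi$ with the functions $\chi_0(\cdot-j)$, and write
$$\chi_0(s)\tilde\psi(s+j)=\tilde\psi(j)\chi_0(s)+\tilde\psi'(j)\chi_1(s)+\psi_j(s).$$
Taylor's formula gives $\|\psi_j\|_q\le CJ^{-q}\|\psi\|_q$. Finally, $e^{\lambda\tau}+|j|\le4J$. ∎

Since $0<\kappa\le(q-1)\lambda$, we can fix $\tau_0\ge1$ with
$$C_1\sum_{j\in\mathbb Z}(e^{\lambda\tau_0}+|j|)^{-q}\le\tfrac14e^{-\kappa\tau_0/2}.\tag{10}$$
Then fix $\eta_0\le\varepsilon_0/6$ such that, for $\tau=\tau_0$ and $\eta\le\eta_0$, the lemma applies and the maps $x\mapsto y_j$, $|j|\le3e^{\Lambda\tau_0}$, have Jacobian in $[1/2,2]$.

Suppose that $L_{\tau_0}v=e^{z\tau_0}v$ with $\operatorname{Re}z\ge-\kappa/2$. Then (9) and (10) give $\|n\|_{L^p}\le\frac12\|n\|_{L^p}+C\|m\|_{L^p}$. Hence
$$\|n\|_{L^p(\mu)}\le C\|m\|_{L^p(\mu)}\qquad(1\le p\le\infty,\ \eta\le\eta_0).\tag{11}$$

**3.3** We now compare special Birkhoff integrals on neighbouring horocycles. For $\psi\in\{\chi_0,\chi_1,\chi_2\}$, $\eta\le\eta_0$ and $|\sigma|\le\varepsilon_0$, define the *defect*
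$$E_t=\langle\varphi_t,\psi\rangle^\eta_{k_\sigma x}-\int\psi(H(s)/\eta)\,\varphi_{t+\Delta(s)}(h_sx)\,ds .\tag{12}$$

**Lemma.** *If $|\sigma|\le B\eta$, then for all $t,t'\in\mathbb R$,*
$$|E_t|\le C_B\,e^{-\kappa|t|}[\varphi],\qquad |E_t-E_{t'}|\le C_B\,\eta^2|t-t'|^\gamma[\varphi].\tag{13}$$

*Proof.* For $t\le0$, the first bound follows from $\|\varphi_t\|_0\le e^{\lambda t}\|\varphi\|_0$. By (5),
$$E_t=\int\psi(H(s)/\eta)\int_0^{\Sigma(s)}f(g_t\Gamma(s,l))\,w(s,l)\,dl\,ds .$$
The domain of integration has area at most $C_B\eta^2$. This gives the second bound.

For $t\ge0$, replace $f(g_t\Gamma(s,l))$ by $f(g_{t+\Delta(s)}h_sx)$. The error is $O(e^{-\lambda\gamma t}\|f\|_\gamma)$. By (6), what remains is the integral of Lemma 2.3, with $F=f$ and $A=-\psi(H/\eta)\Delta'$. Since $|\Delta'|\le C_B\eta$ and $\Delta'$ is bounded in $C^\gamma$, we have $\|A\|_{q-1}\le C_B$. ∎

**3.4** The integrals
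$$V^+(z)=\int_0^\infty e^{-zt}\varphi_t\,dt,\qquad V^-(z)=\int_{-\infty}^0e^{-zt}\varphi_t\,dt$$
converge in $C^0(M)$ for $\operatorname{Re}z>\Lambda$ and $\operatorname{Re}z<\lambda$ respectively. For every real $\tau$,
$$e^{-z\tau}L_\tau V^\pm(z)=V^\pm(z)\mp\int_0^\tau e^{-zt}\varphi_t\,dt .\tag{14}$$
Integrating (12) against $e^{-zt}$ gives
$$\langle V^\pm(z),\psi\rangle^\eta_{k_\sigma x}-\langle V^\pm(z),e^{z\Delta}\psi(H/\eta)\rangle_x=\int_{\mathbb R_\pm}e^{-zt}E_t\,dt\ \mp\ Y(z),\tag{15}$$
where $Y$ is the entire function
$$Y(z)=\int\psi(H(s)/\eta)\,e^{z\Delta(s)}\int_0^{\Delta(s)}e^{-zt}\varphi_t(h_sx)\,dt\,ds .$$

## 4. The obstructions

**4.1 Proposition.** *The map $\varphi\mapsto V^+(z)$ extends meromorphically to $\operatorname{Re}z>-\kappa/2$, as a bounded operator from $(C^r(M),[\,\cdot\,])$ to $\mathcal B$. The coefficients of its principal parts have finite rank.*

*Proof.* We work at scale $\eta_0$. The sign $\equiv$ denotes equality up to a term which is linear in $\varphi$, holomorphic in $\operatorname{Re}z>-\kappa/2$, and bounded there by $Ce^{C|z|}[\varphi]$, uniformly in the base point.

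Let $\tilde{\mathcal B}$ be the Banach space of all bounded maps $x\mapsto v_x$ from $M$ to the dual of $\mathcal T_1$. The formula $v_x=\langle v,\cdot\rangle_x^{\eta_0}$ identifies $\mathcal B$ with a closed subspace of $\tilde{\mathcal B}$, with an equivalent norm. Using the data of (9) for $\tau=\tau_0$, define $Z:\tilde{\mathcal B}\to\tilde{\mathcal B}$ and $Q:\ell^\infty(M\times\{0,1\})\to\tilde{\mathcal B}$ by
$$(Zv)_x(\psi)=\sum_jv_{y_j}(\psi_j),\qquad (Qc)_x(\psi)=\sum_j\big(a_jc(y_j,0)+b_jc(y_j,1)\big).$$
Both are bounded. By (10), $\|e^{-z\tau_0}Z\|\le1/4$ on the half-plane.

Choose finitely many points $x_l$ such that every $y\in M$ can be written $y=k_\sigma g_th_ax_l$, with $|\sigma|,|t|,|a|$ much smaller than $\eta_0$. Fix one such expression for each $y$. By (15), (8) and (14),
$$V^+(z)_y(\chi_i)\equiv V^+(z)_{x_l}(\psi_{y,i,z})\qquad(i=0,1),$$
where
$$\psi_{y,i,z}(s)=e^{zt}\,\big(e^{z\Delta}\chi_i(H/\eta_0)\big)\big(T_{t,h_ax_l}(\eta_0s-a)\big).\tag{16}$$
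Here $H$ and $\Delta$ are taken at the base point $g_th_ax_l$. These test functions are entire in $z$ and supported in $[-3/4,3/4]$. They satisfy
$$\|\psi_{y,i,z}\|_r\le C(1+|z|)^2e^{|\operatorname{Re}z|/2}.\tag{17}$$

Put $(P(z)v)(y,i)=v_{x_l}(\psi_{y,i,z})$. By (14) and (9), for $\operatorname{Re}z>\Lambda$,
$$(I-K(z))\,V^+(z)\equiv0,\qquad K(z)=e^{-z\tau_0}\big(Z+QP(z)\big).\tag{18}$$

Let $\Pi_N\psi$ be the $N$-th Fourier partial sum of $\psi$ on $[-\pi,\pi]$, multiplied by a fixed smooth function $\chi_3\in\mathcal T_1$ equal to $1$ on $[-3/4,3/4]$. For $\psi$ supported in that interval,
$$\|\psi-\Pi_N\psi\|_q\le CN^{-(r-q)/2}\|\psi\|_r .\tag{19}$$
Replacing $\psi_{y,i,z}$ by $\Pi_N\psi_{y,i,z}$ therefore approximates $P(z)$ in norm by operators $P_N(z)$ of finite rank. So $P(z)$ is compact.

By (17), $\|K(z)\|<1$ for large real $z$. The analytic Fredholm theorem shows that $(I-K(z))^{-1}$ is meromorphic on the half-plane, with principal parts of finite rank. Now (18) gives the extension of $V^+$. Its image in $\tilde{\mathcal B}/\mathcal B$ vanishes by analytic continuation, so it takes values in $\mathcal B$. ∎

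**4.2** Let $\mathcal R$ be the set of poles of this operator in $\operatorname{Re}z\ge0$. They satisfy $\operatorname{Re}\zeta\le\Lambda$. Let $\sum_{j\ge1}A_j(z-\zeta)^{-j}$ be the principal part at $\zeta\in\mathcal R$. We define $\mathcal I_\zeta$ as the span of the forms $\ell\circ A_j$, with $\ell\in\mathcal B^*$ and $j\ge1$. This space is nonzero and finite-dimensional.

With this definition, **condition (i) says that the function $V^+$ attached to $\varphi$ has no pole in $\operatorname{Re}z\ge0$.**

Replacing $\varphi$ by $L_t\varphi$ multiplies $V^+$ by $e^{zt}$, up to an entire function. Hence
$$A_jL_t=e^{\zeta t}\sum_{i\ge0}\frac{t^i}{i!}A_{j+i},$$
which is the assertion of the theorem about the transpose of $L_t$.

The proposition also holds with any $r'\in(q,r)$ in place of $r$. So the elements of $\mathcal I_\zeta$ are continuous for the $C^{r'}$ norm. Their invariance is proved in 6.1.

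**4.3** Put $\delta_1=\gamma\kappa/16$.

**Lemma.** *If $\varphi$ satisfies (i), then $\|V^+(z)\|\le\exp(|z|^C)$ for $\operatorname{Re}z\ge\delta_1$ and $|z|$ large.*

*Proof.* Consider the disc $|z-R|\le R$, with $R$ large. By (17) and (19), there is $N\le R^C$ such that $K(z)-e^{-z\tau_0}QP_N(z)$ has norm at most $1/2$ on the disc. Let $G(z)$ be the inverse of $I$ minus this operator.

Factor $e^{-z\tau_0}QP_N(z)=W(z)A$, where $Av$ is the list of the numbers $v_{x_l}(\chi_3e^{ij\,\cdot})$, $|j|\le N$. The length of this list, and the norms of $A$ and $W(z)$, are at most $R^C$. At the centre of the disc, $\|W(R)\|\le R^Ce^{-R/2}$.

Put $d(z)=\det(I-AG(z)W(z))$. Then $|d|\le\exp(R^C)$ on the disc, and $|d(R)|\ge1/2$. Moreover
$$(I-K)^{-1}=G+GW(I-AGW)^{-1}AG .$$
Cramer's rule and (18) give $\|d(z)V^+(z)\|\le\exp(R^C)$ on the disc.

The mean of $\log|d|$ over the boundary circle is at least $-\log2$. So the mean of $\log^+(1/|d|)$ is at most $R^C$, after increasing $C$. The same then holds for the mean of $\log^+\|V^+\|$.

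By (i), the function $\log^+\|V^+\|$ is subharmonic on the disc. The Poisson formula bounds it by $CR^{C+1}$ at all points at distance at least $\delta_1/2$ from the boundary. A point with $\operatorname{Re}z\ge\delta_1$ is such a point when $R=|z|^2/\delta_1$. ∎

## 5. The estimate at high frequency

**5.1** In the strip $|\operatorname{Re}z|<\kappa/2$, put $V=V^++V^-$. The identities (14) and (15) persist by analytic continuation. Adding the two signs, we get
$$L_\tau V(z)=e^{z\tau}V(z),\tag{20}$$
$$\langle V(z),\psi\rangle^\eta_{k_\sigma x}=\langle V(z),e^{z\Delta}\psi(H/\eta)\rangle_x+\hat E(z),\qquad \hat E(z)=\int_{\mathbb R}e^{-zt}E_t\,dt .\tag{21}$$

**Proposition.** *There are $\Omega$ and $C$ such that, for every $\varphi\in C^r(M)$, the function $V$ has no pole in the region $|\operatorname{Re}z|\le\delta_1$, $|\operatorname{Im}z|\ge\Omega$, and satisfies there*
$$\|V(z)\|\le C\,|\operatorname{Im}z|^{-1-\gamma/2}\,[\varphi].$$

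It is enough to prove the inequality away from the poles. We put
$$v=V(z),\qquad \omega=\operatorname{Im}z,\qquad \eta=|\omega|^{-1/2},\qquad p=8/\gamma .$$
Note that $\delta_1\le\lambda/2p$. The scale $\eta$ is the one at which, by (7) and (21), stable holonomy acts on test functions as multiplication by a character.

Let $n$ and $m$ be as in 3.1. Let $n^*(x)$ be the norm of $\langle v,\cdot\rangle^\eta_x$ on $\mathcal T_4$. A partition of unity and (8) give $\|n^*\|_{L^p}\le C\|n\|_{L^p}$.

We will choose a large $\tau$, then $B\ge1$, and finally $\Omega$. The symbol $o(1)$ denotes a quantity which tends to $0$ with $\eta$, for fixed $\tau$ and $B$, uniformly in all other variables.

**5.2** Let $\mathcal E$ be the supremum of $|\hat E(z)|$ over $x\in M$, $\psi\in\{\chi_0,\chi_1,\chi_2\}$ and $|\sigma|\le Be^{\Lambda\tau}\eta$. With $t_1=\pi/|\omega|$ we have $|e^{zt_1}-1|\ge1$ and
$$(e^{zt_1}-1)\hat E(z)=\int e^{-zt}(E_{t+t_1}-E_t)\,dt .$$
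By (13),
$$|E_{t+t_1}-E_t|\le C_{\tau,B}\min(|\omega|^{-r},e^{-\kappa|t|})\,[\varphi]\le C_{\tau,B}\,|\omega|^{-r(1-\gamma/8)}e^{-2\delta_1|t|}\,[\varphi].$$
Since $r(1-\gamma/8)\ge1+3\gamma/4$, it follows that
$$\mathcal E\le C_{\tau,B}\,|\omega|^{-1-3\gamma/4}[\varphi].\tag{22}$$

**5.3** We next bound $n$ in $L^p$. In this paragraph the constants $C$ do not depend on $\tau$ or $B$.

Let $\psi$ be $\chi_0$ or $\chi_1$, and write $\psi(s)=\int\hat\psi(b)e^{ibs}\,db$. With $J=J_\tau(x)$, define
$$F_x(a)=\langle v,\chi_2\,\psi(J(\cdot-a))\rangle^\eta_x,\qquad c_x(b)=\langle v,\chi_2\,e^{iJb\,\cdot}\rangle^\eta_x .$$

Let $|a|\le1$. By (8) and (20), the number $\langle v,\psi\rangle^\eta_{g_\tau h_{\eta a}x}$ is $e^{z\tau}$ times the value of $\langle v,\cdot\rangle^\eta_x$ on the function
$$s\mapsto\psi\big(\eta^{-1}T_{\tau,h_{\eta a}x}(\eta(s-a))\big).$$
This function differs from $\psi(J(s-a))$ by $o(1)$ in $\mathcal T_2$. Hence
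$$|\langle v,\psi\rangle^\eta_{g_\tau h_{\eta a}x}|\le e^{\delta_1\tau}|F_x(a)|+o(1)\,n^*(x).\tag{23}$$

We have $F_x(a)=\int\hat\psi(b)c_x(b)e^{-iJab}\,db$. The Hausdorff–Young inequality, followed by Hölder's inequality, gives
$$J\int|F_x(a)|^p\,da\le C\int\rho(b)\,|c_x(b)|^p\,db,\tag{24}$$
where $\rho(b)=\big((1+|b|)|\hat\psi(b)|\big)^p$ is rapidly decreasing.

For every $b$ we have the crude bound $|c_x(b)|\le C(1+e^{\Lambda\tau}|b|)^2n^*(x)$. Choose $B$ so that, for both choices of $\psi$,
$$\int_{|b|>B}\rho(b)(1+e^{\Lambda\tau}|b|)^{2p}\,db\le1 .$$

For $|b|\le B$, apply (21) to $\chi_2$, with $\sigma=\sigma(x)=-\operatorname{sgn}(\omega)\,\eta\,J_\tau(x)\,b$. We have $z\eta^2=i\operatorname{sgn}\omega+o(1)$. So by (7), the function $e^{z\Delta(\eta s)}\chi_2(H(\eta s)/\eta)$ differs from $e^{iJbs}\chi_2(s)$ by $o(1)$ in $\mathcal T_4$. Therefore
$$|c_x(b)|\le C\,n^*(k_{\sigma(x)}x)+o(1)\,n^*(x)+\mathcal E .$$
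Since $J_\tau$ is $C^1$, the map $x\mapsto k_{\sigma(x)}x$ tends to the identity in $C^1$. For small $\eta$ it is a diffeomorphism with Jacobian in $[1/2,2]$.

Now integrate (24) over $M$, using these two bounds on $c_x(b)$ and $J\ge e^{\lambda\tau}$. We obtain
$$\int_M\int|F_x(a)|^p\,da\,d\mu(x)\le Ce^{-\lambda\tau}\big(\|n\|_{L^p}+\mathcal E\big)^p .$$
The maps $x\mapsto g_\tau h_{\eta a}x$, $|a|\le1$, also have Jacobian in $[1/2,2]$. Integrating the $p$-th power of (23) over $x$ and $a$ thus gives
$$\|m\|_{L^p}\le Ce^{-\lambda\tau/2p}\big(\|n\|_{L^p}+\mathcal E\big)+o(1)\,\|n\|_{L^p}.$$
By (20), the inequality (11) applies to $v$. Also $\|n\|_{L^p}$ is finite. We fix $\tau$ large, then $B$ as above, then $\Omega$ large, and conclude that
$$\|n\|_{L^p}\le\mathcal E .\tag{25}$$

**5.4** It remains to pass from (25) to the norm of $\mathcal B$. Fix $x$, and consider the points $y$ such that $x=k_\sigma g_th_ay$ with $|\sigma|,|t|,|a|\le\eta$. They form a set of measure at least $C^{-1}\eta^3$.

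By (21), (20) and (8), the number $\langle v,\chi_i\rangle^\eta_x$, for $i=0,1$, differs by at most $\mathcal E$ from the value of $\langle v,\cdot\rangle^\eta_y$ on a test function of the form (16), with $\eta$ in place of $\eta_0$. By (7), these test functions are bounded in $\mathcal T_4$. So $m(x)\le Cn^*(y)+2\mathcal E$.

Averaging over $y$, and using (25) and then (11) for the supremum norm, we get
$$\sup n\le C\sup m\le C\eta^{-3/p}\mathcal E .$$

Finally, let $x\in M$ and $\psi\in\mathcal T_1$, with $\|\psi\|_q\le1$. Choose $t\ge0$ such that $x'=g_{-t}x$ satisfies $J_t(x')=1/\eta$. Then $e^{\lambda t}\le1/\eta$, and
$$\langle v,\psi\rangle_x=e^{zt}\,\langle v,\psi(T_{t,x'}(\eta\,\cdot))\rangle^\eta_{x'} .$$
By (2), the test function on the right lies in a fixed bounded subset of some $\mathcal T_c$. Hence
$$\|v\|\le C\eta^{-\delta_1/\lambda}\sup n\le C\eta^{-4/p}\mathcal E=C|\omega|^{\gamma/4}\mathcal E .$$
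Together with (22), this proves the proposition. ∎

## 6. Proof of the theorem

**6.1** Clearly (iv) implies (iii), and (iii) implies (ii). The theorem of Gottschalk and Hedlund [GH] states that, for a minimal flow on a compact metric space, a continuous function with bounded integrals along one half-orbit is a continuous coboundary. So (ii) implies (iii).

Assume (iii), with $u$ of mean zero. Then
$$\langle\varphi_t,\psi\rangle_x=-\int\psi'(s)\,u(g_th_sx)\,ds .$$
Approximating $u$ uniformly by smooth functions of mean zero and using Lemma 2.3, we see that $\|\varphi_t\|\to0$ as $t\to+\infty$.

So the integral defining $V^+(z)$ converges in $\mathcal B$ for $\operatorname{Re}z>0$, and $\operatorname{Re}z\cdot\|V^+(z)\|\to0$ as $\operatorname{Re}z\to0^+$. Hence $V^+$ has no pole in $\operatorname{Re}z\ge0$, which is (i). In particular, the elements of $\mathcal I_\zeta$ are invariant distributions.

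**6.2** By Propositions 4.1 and 5.1, the operator $V^+$ has finitely many poles in $|\operatorname{Re}z|\le\delta_1$. Fix $\delta\in(0,\delta_1]$ such that none lies in $-\delta\le\operatorname{Re}z<0$. Then for every $\varphi\in C^r(M)$,
$$\|V(-\delta+i\omega)\|\le C(1+|\omega|)^{-1-\gamma/2}[\varphi].\tag{26}$$

Assume (i). Then $V^+$ is holomorphic in $\operatorname{Re}z\ge-\delta$. It is bounded on the strip $-\delta\le\operatorname{Re}z\le\delta_1$, because $V$ and $V^-$ are. It is also bounded on the line $\operatorname{Re}z=\Lambda+1$. By Lemma 4.3 and the Phragmén–Lindelöf principle, it is bounded on the whole strip $-\delta\le\operatorname{Re}z\le\Lambda+1$.

For $\varrho\in C_c^\infty(\mathbb R)$, put $\tilde\varrho(z)=\int\varrho(t)e^{zt}\,dt$. This function decreases rapidly in vertical strips. Fourier inversion gives
$$\int\varrho(t)\varphi_t\,dt=\frac1{2\pi i}\int_{\operatorname{Re}z=\Lambda+1}\tilde\varrho\,V^+\,dz+\frac1{2\pi i}\int_{\operatorname{Re}z=-\delta}\tilde\varrho\,V^-\,dz .$$
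We move the first contour to $\operatorname{Re}z=-\delta$ and find
$$\int\varrho(t)\varphi_t\,dt=\frac1{2\pi i}\int_{\operatorname{Re}z=-\delta}\tilde\varrho(z)\,V(z)\,dz .\tag{27}$$
Let $\varrho$ tend to a Dirac mass. By (26),
$$\|\varphi_t\|\le Ce^{-\delta t}[\varphi].\tag{28}$$

**6.3** We deduce (iv) from (28). Let $\Psi$ be smooth, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. For integers $j\ge0$, put
$$u_j(x)=-\int_0^\infty\Psi(s)\,\varphi_j(h_sg_{-j}x)\,ds .$$
With $x'=g_{-j-1}x$, a change of variables gives
$$u_{j+1}(x)-u_j(x)=\langle\varphi_{j+1},\ \Psi\circ T_{1,x'}-\Psi\rangle_{x'} .$$
These test functions are bounded in $\mathcal T_1$. So by (28), $\|u_{j+1}-u_j\|_0\le Ce^{-\delta j}\|\varphi\|_r$.

On the other hand, $\|u_j\|_1\le Ce^{Cj}\|\varphi\|_1$. By interpolation, $u_j$ converges in $C^\alpha$ for some $\alpha>0$ independent of $\varphi$. The limit $u$ satisfies $\|u\|_\alpha\le C\|\varphi\|_r$.

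To check the equation, fix $a\in\mathbb R$ and write $g_{-j}h_ax=h_{a_j}g_{-j}x$, so that $a_j\to0$. For large $j$,
$$u_j(h_ax)-u_j(x)=\int_0^a\varphi(h_sx)\,ds+\langle\varphi_j,\ \Psi-\Psi(\cdot-a_j)\rangle_{g_{-j}x}.$$
The last term tends to $0$ by (28). Hence $Uu=\varphi$, and the four conditions are equivalent.

**6.4** It remains to show that $\mathcal R$ is infinite. Suppose instead that (i) amounts to $N<\infty$ linear conditions.

Choose $N+1$ disjoint boxes with $C^r$ coordinates $(s,t,\sigma)\mapsto k_\sigma g_th_sx_l$, where $|s|,|t|,|\sigma|<\varepsilon<1$. Let $\varrho\ge0$ be a nonzero smooth function with compact support in $(-\varepsilon,\varepsilon)$. For $\omega\ge1$, let $\varphi^l$ be equal to $e^{i\omega t}\varrho(s)\varrho(t)\varrho(\sigma)$ in the $l$-th box, and to $0$ elsewhere. In these coordinates $S=\partial_\sigma$, so $[\varphi^l]\le C\omega^\gamma$.

Some combination $\varphi=\sum c_l\varphi^l$ satisfies (i), with all $|c_l|\le1$ and one coefficient $c_{l_0}$ equal to $1$. At the point $x=x_{l_0}$,
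$$\int\varrho(t)e^{-i\omega t}\langle\varphi_t,\varrho\rangle_x\,dt=\iint\varrho(t)^2\varrho(s)^2J_t(h_sx)\,ds\,dt .$$
The right side is bounded below by a positive constant independent of $\omega$. By (26), and (27) applied to $\varrho(t)e^{-i\omega t}$, the left side is $O(\omega^{-1}[\varphi])=O(\omega^{\gamma-1})$. Since $\gamma<1$, this is a contradiction for large $\omega$. The theorem is proved. ∎

## References

[AB] A. Adam, V. Baladi, "Horocycle averages on closed manifolds and transfer operators", *Tunisian J. Math.* **4** (2022) 387–441.

[CG] M. Cekić, C. Guillarmou, "First band of Ruelle resonances for contact Anosov flows in dimension 3", *Comm. Math. Phys.* **386** (2021) 1289–1318.

[Do] D. Dolgopyat, "On decay of correlations in Anosov flows", *Ann. of Math.* **147** (1998) 357–390.

[FF] L. Flaminio, G. Forni, "Invariant distributions and time averages for horocycle flows", *Duke Math. J.* **119** (2003) 465–526.

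[FGL] F. Faure, S. Gouëzel, E. Lanneau, "Ruelle spectrum of linear pseudo-Anosov maps", *J. Éc. polytech. Math.* **6** (2019) 811–877.

[FT] F. Faure, M. Tsujii, "Band structure of the Ruelle spectrum of contact Anosov flows", *C. R. Math. Acad. Sci. Paris* **351** (2013) 385–391.

[GF] C. Guillarmou, F. Faure, "Horocyclic invariance of Ruelle resonant states for contact Anosov flows in dimension 3", *Math. Res. Lett.* **25** (2018) 1405–1427.

[GH] W. H. Gottschalk, G. A. Hedlund, *Topological Dynamics*, Amer. Math. Soc. Colloq. Publ. **36** (1955).

[GK] I. C. Gohberg, M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Transl. Math. Monogr. **18**, Amer. Math. Soc. (1969).

[GL] P. Giulietti, C. Liverani, "Parabolic dynamics and anisotropic Banach spaces", *J. Eur. Math. Soc.* **21** (2019) 2793–2858.

[HK] S. Hurder, A. Katok, "Differentiability, rigidity and Godbillon–Vey classes for Anosov flows", *Publ. Math. IHÉS* **72** (1990) 5–61.

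[Li] C. Liverani, "On contact Anosov flows", *Ann. of Math.* **159** (2004) 1275–1312.

[MMY] S. Marmi, P. Moussa, J.-C. Yoccoz, "On the cohomological equation for interval exchange maps", arXiv:math/0304469 (2003).
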